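\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\loc}{\mathrm{loc}}

\title[Blow-up for a nonlinear point interaction]{Universality and Stability of Self-Similar Blow-up for the Schr\"odinger Equation with a Nonlinear Point Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the blow-up of the one-dimensional Schr\"odinger equation with a focusing power nonlinearity concentrated at the origin, for all mass-supercritical powers and all initial data in $H^1$. Every solution either stays bounded in $H^1$ or blows up in finite time. In the second case it converges after rescaling to one explicit self-similar profile, up to a constant phase. The blow-up time depends continuously on the data, so blow-up is stable. The proof rests on a rotation of the contour in an oscillatory integral of the Green's function, which reveals a coercive combination of mass and energy in similarity variables.
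\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our aim is a complete description of the singularities that form in the Schr\"odinger equation with a focusing, mass-supercritical nonlinearity supported at one point. We show that all of them are self-similar, with one and the same profile. Along the way we find that blow-up is stable and that global solutions are bounded.

Linear point interactions are a classical subject \cite{AGHH}. If the strength of a $\delta$-interaction depends on the wave function, one arrives at the problem
\begin{subequations}\label{NLS}
\begin{align}
i\partial_t\psi(t,x)&=-\partial_x^2\psi(t,x),&&t>0,\ x\in\R\setminus\{0\},\\
\partial_x\psi(t,0^+)-\partial_x\psi(t,0^-)&=-|\psi(t,0)|^{p-1}\psi(t,0),&&t>0,\\
\psi(0,\cdot)&=\psi_0\in H^1(\R).
\end{align}
\end{subequations}
Well-posedness and the existence of blow-up solutions go back to Adami and Teta \cite{AT}; see also \cite{KK} and the review \cite{Te}. The critical Sobolev index is $\sigma_c=\frac12-\frac1{p-1}$, and we consider the whole mass-supercritical range $p>3$. Holmer and Liu \cite{HL1} found the sharp threshold between global existence and blow-up below the ground state, and scattering in this regime was proved in \cite{AFH}.

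The work closest to ours is \cite{HL2}, where Holmer and Liu construct an exactly self-similar blow-up solution for every $p>3$ by means of parabolic cylinder functions. That solution has infinite mass. To our knowledge it has remained open whether it describes the blow-up of any $H^1$-solution, whether it is stable, and whether faster blow-up can occur.

The same questions are long-standing for the translation invariant equation. There numerical evidence points to self-similar blow-up for generic data \cite{SS}, while the rigorous results concern slightly supercritical powers \cite{BMR,MRS10} or particular solutions \cite{DS}, and other kinds of blow-up exist \cite{MRS14}. Classifications for arbitrary data are known for semilinear heat and wave equations \cite{GK85,GK87,MZ03,MZ07}. They rely on a Lyapunov functional in similarity variables, and we are not aware of such a classification for any mass-supercritical Schr\"odinger equation.

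To state our result, let $\mu=\frac1{2(p-1)}$. There is exactly one $\omega_*\in\R$ for which the function
\begin{equation}\label{m}
m(\omega)=\frac{e^{i\pi/4}\,\Gamma(\mu+i\omega)}{2\,\Gamma(\mu+\frac12+i\omega)}
\end{equation}
is real, and $m(\omega_*)>0$. Put $\beta=\mu+i\omega_*$, $A=m(\omega_*)^{-1/(p-1)}$, and
\begin{equation}\label{Q}
Q(y)=\frac{A^p}{2\sqrt\pi}\int_0^\infty\rho^{-1/2}e^{-\frac{y^2}{4\rho}}(1-i\rho)^{-\beta-\frac12}\,d\rho,\qquad y\in\R.
\end{equation}
This is the profile of \cite{HL2} in a different representation. Theorem~\ref{thm_main} shows that \emph{every} solution of \eqref{NLS} with finite maximal time $T$ satisfies
\begin{equation}\label{main}
\psi(t,x)=\frac{e^{i\gamma}}{(T-t)^{\beta}}\left(Q\Big(\frac{x}{\sqrt{T-t}}\Big)+\mathcal O\big((T-t)^\varepsilon\big)\right),\qquad t\uparrow T,
\end{equation}
uniformly in $x\in\R$, for some $\gamma\in\R$ and $\varepsilon>0$. No smallness, symmetry or weight is required of $\psi_0$. The theorem also gives the exact growth of $\|\partial_x\psi(t)\|_{L^2}$ and the singularity left at time $T$. Continuity of $T$ and boundedness of global solutions are proved in Corollaries~\ref{cor_stab} and~\ref{cor_global}.

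\medskip

One of our tools is a contour rotation, as in the method of Aharonov, Behrndt, Colombo and Schlosser \cite{ABCS} for linear point interactions. They express the solution through the Green's function and rotate the resulting oscillatory integrals into the complex plane, which is possible for holomorphic data. We apply such a rotation in the time variable, with the holomorphic functions $(T-t)^{-\mu-i\omega}$ in the role of their plane waves. In similarity variables the Green's function at the origin acts as the Fourier multiplier \eqref{m}. In Section~\ref{sec_green} the rotation turns $\Im m$ into a positive multiple of a strictly monotone function. Since $\Im m$ therefore changes sign only once, a suitable combination of the mass and energy identities is coercive. This yields the a priori estimates of Section~\ref{sec_apriori}. In Section~\ref{sec_rate} we exclude faster blow-up by continuing the self-similar solution around its singular time through the upper half-plane. The asymptotics \eqref{main} follow in Section~\ref{sec_asymp}.

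The overall scheme, which consists of similarity variables with a variable centre, a dissipation bound and a rigidity statement, is modelled on \cite{AM,GK85,GK87,MZ03}. A sign property of the Green's function at the origin, in the original time variable, was used in \cite{HKV} to prove scattering for the defocusing cubic equation.

\section{Green's function in similarity variables and the self-similar solution}\label{sec_green}

This section reduces \eqref{NLS} to a convolution equation and analyses its symbol. Throughout, $p>3$ is fixed, so that
\[
0<\mu<\tfrac14,\qquad \sigma_c=\tfrac12-2\mu,\qquad p\mu=\mu+\tfrac12,\qquad (p+1)\mu=1-\sigma_c.
\]
We write $\widehat g(\omega)=\int_\R e^{-i\omega\tau}g(\tau)d\tau$ and $\langle\omega\rangle=(1+\omega^2)^{1/2}$, and we use principal branches of all powers. With $z(t)=\psi(t,0)$ and $f=|z|^{p-1}z$, the problem \eqref{NLS} is understood as
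\begin{equation}\label{duh}
\psi(t,x)=(e^{it\partial_x^2}\psi_0)(x)+i\int_0^tG(t-s,x)f(s)\,ds,\qquad G(t,x)=\frac{1}{2\sqrt{i\pi t}}e^{-\frac{x^2}{4it}},
\end{equation}
or, after Fourier transformation in $x$, as
\begin{equation}\label{duhF}
e^{ik^2t}\widehat\psi(t,k)=\widehat\psi_0(k)+i\int_0^te^{ik^2s}f(s)\,ds.
\end{equation}

We use the following standard facts \cite{AT,HL1,KK}. For $\psi_0\in H^1(\R)$ there is a unique maximal solution $\psi\in C([0,T);H^1(\R))$, and $\|\psi(t)\|_{H^1}$ is unbounded if $T<\infty$. The norm $\|\psi(t)\|_{L^2}$ and the energy
\begin{equation}\label{energy}
E=\tfrac12\|\partial_x\psi(t)\|_{L^2}^2-\tfrac1{p+1}|z(t)|^{p+1}
\end{equation}
are conserved. If $\psi_{0,j}\to\psi_0$ in $H^1$ and $S<T$, then $T_j>S$ for large $j$, and $z_j\to z$ uniformly on $[0,S]$.

Let $z_0(t)=(e^{it\partial_x^2}\psi_0)(0)$ and extend $f$ by zero to $t<0$. At $x=0$ the equation \eqref{duh} becomes
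\begin{equation}\label{abel}
z=z_0+If,\qquad If(t):=\frac{e^{i\pi/4}}{2\sqrt\pi}\int_0^\infty r^{-1/2}f(t-r)\,dr.
\end{equation}
From now on $R$ denotes an upper bound for $\|\psi_0\|_{H^1}$. Then
\begin{equation}\label{kin}
|z_0(t)|\le R\qquad\text{and}\qquad\|\partial_x\psi(t)\|_{L^2}^2\le R^2+|z(t)|^{p+1}.
\end{equation}
We first record that a single value of $z$ controls the solution on the natural time scale.

\begin{lem}\label{lem_local}
There is $c_0>0$, depending only on $p$, with the following property. If $t_1\in[0,T)$ and $M\ge\max\{1+R,|z(t_1)|\}$, then $t_1+c_0M^{-1/\mu}<T$ and $|z|\le2M$ on $[t_1,t_1+c_0M^{-1/\mu}]$.
\end{lem}

\begin{proof}
The Cauchy--Schwarz inequality on the Fourier side gives $|(e^{is\partial_x^2}\phi)(0)-\phi(0)|\le Cs^{1/4}\|\phi'\|_{L^2}$ for $s\ge0$. By \eqref{kin} we have $\|\partial_x\psi(t_1)\|_{L^2}^2\le2M^{p+1}$. We restart \eqref{abel} at $t_1$. As long as $|z|\le2M$ and $s\le c_0M^{-2(p-1)}$, we obtain
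\[
|z(t_1+s)|\le M+Cs^{1/4}M^{\frac{p+1}2}+Cs^{1/2}M^p\le\big(1+Cc_0^{1/4}+Cc_0^{1/2}\big)M\le\tfrac32M,
\]
provided $c_0$ is small. By continuity the bound persists on the whole interval, and by \eqref{kin} the solution cannot blow up there.
\end{proof}

For a finite $S\in(0,T]$ and $\tau\ge\tau_0:=-\log S$, the \emph{similarity variables with centre} $S$ are
\begin{equation}\label{sim}
u(\tau)=e^{-\mu\tau}z(S-e^{-\tau}),\qquad u_0(\tau)=e^{-\mu\tau}z_0(S-e^{-\tau}),\qquad g=|u|^{p-1}u.
\end{equation}
All three functions are extended by zero to $\tau<\tau_0$. Note that $g(\tau)=e^{-p\mu\tau}f(S-e^{-\tau})$. The same substitution in the integral turns \eqref{abel} into
\begin{equation}\label{conv}
u=u_0+K*g,\qquad K(\xi)=\frac{e^{i\pi/4}}{2\sqrt\pi}\,e^{-\mu\xi}(1-e^{-\xi})^{-1/2}\,\mathbf 1_{\xi>0}.
\end{equation}
Everything that follows depends on the next lemma. The existence and uniqueness of $\omega_*$ were obtained in \cite{HL2}, in another parametrization and by another method.

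\begin{lem}\label{lem_m}
The function $m$ in \eqref{m} has the following properties.
\begin{enumerate}
\item[(i)] It equals $\widehat K$, it is smooth and has no zeros, and $|m(\omega)|\le C\langle\omega\rangle^{-1/2}$.
\item[(ii)] With $\alpha=\frac14-\mu$ and $q=e^{-2\pi\omega}$ one has
\begin{equation}\label{rot}
(1-qe^{2\pi i\mu})\,m(\omega)=\frac1{2\sqrt\pi}\int_0^{2\pi}\frac{e^{-\omega\theta}e^{-i\alpha\theta}}{\sqrt{2\sin(\theta/2)}}\,d\theta.
\end{equation}
\item[(iii)] $\Im m$ has exactly one zero $\omega_*$. Moreover $\omega_*>0$, $m(\omega_*)>0$ and $\Im m'(\omega_*)<0$.
\item[(iv)] There is $c>0$ such that
\begin{equation}\label{coerc}
(\omega_*-\omega)\Im m(\omega)\ge c\,(\omega-\omega_*)^2\langle\omega\rangle^{-5/2},\qquad\omega\in\R.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(i) This follows from Euler's beta integral and Stirling's formula.

(ii) Let $\zeta=\mu+i\omega$. The function $(1-e^{-\xi})^{-1/2}$ is holomorphic and $2\pi i$-periodic in $\Re\xi>0$. We apply Cauchy's theorem in the half-strip $\Re\xi>0$, $-2\pi<\Im\xi<0$, at whose corners the singularities are integrable. This rotates the path onto the segment $\xi=-i\theta$ and gives
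\[
(1-e^{2\pi i\zeta})\int_0^\infty e^{-\zeta\xi}(1-e^{-\xi})^{-1/2}d\xi=-i\int_0^{2\pi}e^{i\zeta\theta}(1-e^{i\theta})^{-1/2}d\theta.
\]
Inserting $1-e^{i\theta}=2\sin(\theta/2)e^{i(\theta-\pi)/2}$ proves \eqref{rot}.

(iii) Multiplying \eqref{rot} by $1-qe^{-2\pi i\mu}$ yields
\begin{equation}\label{rot2}
2\sqrt\pi\,|1-qe^{2\pi i\mu}|^2\,m(\omega)=\int_0^{2\pi}e^{-\omega\theta}\,\frac{e^{-i\alpha\theta}-qe^{-i(\alpha\theta+2\pi\mu)}}{\sqrt{2\sin(\theta/2)}}\,d\theta.
\end{equation}
The imaginary part of the right hand side is $-qH(\omega)$, where
\[
H(\omega)=\int_0^{2\pi}\frac{e^{\omega(2\pi-\theta)}\sin(\alpha\theta)-e^{-\omega\theta}\sin(\alpha\theta+2\pi\mu)}{\sqrt{2\sin(\theta/2)}}\,d\theta.
\]
For $0<\theta<2\pi$ we have $0<\alpha\theta<\alpha\theta+2\pi\mu<\frac\pi2$. Hence $H'>0$ on $\R$, $H(0)<0$, and $H(\omega)\to\infty$ as $\omega\to\infty$. So $H$ has exactly one zero $\omega_*$, which is positive and simple, and $\Im m'(\omega_*)<0$. At $\omega_*$ we have $q<1$, so the integrand in \eqref{rot2} has positive real part.

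(iv) By the proof of (iii) the estimate holds on compact sets. As $\omega\to+\infty$, Watson's lemma gives $qH(\omega)\sim\alpha\Gamma(\frac32)\omega^{-3/2}$, that is, $\Im m(\omega)\sim-\frac\alpha4\omega^{-3/2}$. As $\omega\to-\infty$, Stirling's formula gives $m(\omega)\sim\frac i2|\omega|^{-1/2}$.
\end{proof}

With $A$ and $\beta$ as in the Introduction we define the holomorphic functions
\begin{equation}\label{star}
z_*(w)=A(-w)^{-\beta},\qquad f_*(w)=A^p(-w)^{-\beta-\frac12},\qquad w\in\C\setminus[0,\infty).
\end{equation}
On the negative half-line $f_*=|z_*|^{p-1}z_*$. The boundary values on $\R\setminus\{0\}$ taken from the upper half-plane are denoted by $z_*^+$ and $f_*^+$. The self-similar solution is
\begin{equation}\label{Psi}
\Psi(t,x)=i\int_0^\infty G(r,x)f_*(t-r)\,dr,\qquad t<0,\ x\in\R.
\end{equation}

\begin{prop}\label{prop_ss}
The following assertions hold.
\begin{enumerate}
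\item[(i)] One has $If_*^+=z_*^+$ on $\R\setminus\{0\}$, the Fourier transform of $f_*^+$ is supported in $[0,\infty)$, and $|f_*^+(t)|\ne|z_*^+(t)|^p$ for all $t>0$.
\item[(ii)] One has $\Psi(t,x)=(-t)^{-\beta}Q(x/\sqrt{-t})$ with $Q$ from \eqref{Q}, and $Q(0)=A$.
\item[(iii)] As $t\uparrow0$, $\Psi(t,x)\to B|x|^{-2\beta}$ in $L^2_\loc(\R)$, where $B=\frac{A^p}{2\sqrt\pi}4^\beta\,\Gamma(\beta)e^{i\pi(2\beta+1)/4}$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) For $w<0$ the identity $If_*(w)=z_*(w)$ reads $m(\omega_*)A^p=A$ in similarity variables. Both sides are holomorphic in $\C\setminus[0,\infty)$, so it holds there. Since $|f_*(w)|\le C|w|^{-p\mu}$ and $\frac12<p\mu<1$, it passes to the boundary values by dominated convergence. The same bound in the upper half-plane gives the support property. For $t>0$ we have
\[
|z_*^+(t)|=Ae^{-\pi\omega_*}t^{-\mu}\qquad\text{and}\qquad|f_*^+(t)|=A^pe^{-\pi\omega_*}t^{-p\mu},
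\]
and the last claim follows from $\omega_*>0$.

(ii) In the quadrant $-\frac\pi2\le\arg r\le0$ we have $|G(r,x)|\le C|r|^{-1/2}$, and the integrand in \eqref{Psi} is $\mathcal O(|r|^{-1-\mu})$ at infinity. We may therefore rotate the path to $r=-i\rho$:
\begin{equation}\label{Psi2}
\Psi(t,x)=\frac{A^p}{2\sqrt\pi}\int_0^\infty\rho^{-1/2}e^{-\frac{x^2}{4\rho}}(-t-i\rho)^{-\beta-\frac12}d\rho.
\end{equation}
Rescaling $\rho$ gives the formula, and $Q(0)=If_*(-1)=A$.

(iii) By \eqref{Psi2} we have $|\Psi(t,x)|\le C|x|^{-2\mu}$, which lies in $L^2_\loc(\R)$. For $x\ne0$ we can let $t\uparrow0$ in \eqref{Psi2} and use $\int_0^\infty\rho^{-\beta-1}e^{-x^2/4\rho}d\rho=\Gamma(\beta)(4/x^2)^\beta$.
\end{proof}

\section{A priori estimates in similarity variables}\label{sec_apriori}

We now fix $R,S_0>0$ and consider centres $0<S<T$ with $S\le S_0$. Then $z$ is bounded on $[0,S]$, so $u$ and $g$ decay exponentially. The point is to obtain bounds that do not deteriorate as $S\uparrow T$. In this section and in Theorem~\ref{thm_rate}, constants $C$ depend only on $p$, $R$ and $S_0$. We set
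\[
X=\sup_{a\in\R}\int_a^{a+1}|u|^{p+1}d\tau<\infty,\qquad D=\frac1{2\pi}\int_\R(\omega_*-\omega)\Im m(\omega)\,|\widehat g(\omega)|^2d\omega\ge0,
\]
and $w=K*g=u-u_0$. The first lemma combines the two conservation laws.

\begin{lem}\label{lem_D}
If $\psi_0$ is a Schwartz function, then $D\le C(1+X^{p/(p+1)})$.
\end{lem}

\begin{proof}
Here $z_0$ is smooth, so $z$ and $f$ are H\"older continuous of order $\frac12$ on $[0,S]$ by \eqref{abel}. Taking the jump at $\tau_0$ into account, we get $\|g(\cdot+h)-g\|_{L^2}^2=\mathcal O(h)$ as $h\downarrow0$. In particular $g\in H^{1/4}(\R)$. No quantitative form of this fact will be used.

Since $\bar gu$ is real, Plancherel's theorem gives
\begin{equation}\label{mass}
\frac1{2\pi}\int_\R\Im m\,|\widehat g|^2d\omega=\Im\int_\R\bar gw\,d\tau=-\Im\int_\R\bar gu_0\,d\tau.
\end{equation}
Next, $P(u)=|u|^{p+1}/(p+1)$ is convex, and hence for $h>0$
\[
\Re\int_{\tau_0}^\infty\overline{g(\tau)}\big(u(\tau+h)-u(\tau)\big)d\tau\le\int_{\tau_0}^\infty\big(P(u(\tau+h))-P(u(\tau))\big)d\tau\le0.
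\]
Inserting $u=w+u_0$ and dividing by $h$ we find
\[
\frac1{2\pi}\Re\int_\R\frac{e^{i\omega h}-1}{h}\,m\,|\widehat g|^2d\omega\le-\Re\int_{\tau_0}^\infty\overline{g(\tau)}\,\frac{u_0(\tau+h)-u_0(\tau)}h\,d\tau.
\]
Because $|\omega m(\omega)|\le C\langle\omega\rangle^{1/2}$ and $g\in H^{1/4}$, the left hand side tends to $-\frac1{2\pi}\int\omega\Im m\,|\widehat g|^2d\omega$ as $h\downarrow0$. Adding $\omega_*$ times \eqref{mass} yields
\begin{equation}\label{Dineq}
D\le-\Re\int_{\tau_0}^\infty\bar gu_0'\,d\tau-\omega_*\Im\int_{\tau_0}^\infty\bar gu_0\,d\tau.
\end{equation}

It remains to estimate the right hand side. From $|u_0|\le Re^{-\mu\tau}$, $\tau_0\ge-\log S_0$ and H\"older's inequality we get $\int|gu_0|\,d\tau\le CX^{p/(p+1)}$. Since $u_0'=-\mu u_0+e^{-(\mu+1)\tau}z_0'(S-e^{-\tau})$, the only other term is
\[
J=\int_0^S(S-t)^{1-\sigma_c}\,\overline{f(t)}\,z_0'(t)\,dt.
\]
By \eqref{duhF} the function
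\[
\Phi(t)=\int_\R\overline{\partial_x\psi(t)}\,\partial_xe^{it\partial_x^2}\psi_0\,dx-\|\psi_0'\|_{L^2}^2
\]
satisfies $\Phi(0)=0$ and $\Phi'=\bar fz_0'$, and \eqref{kin} gives $|\Phi|\le C(1+|z|^{(p+1)/2})$. An integration by parts now shows
\begin{align*}
|J|&\le\int_0^S(S-t)^{-\sigma_c}|\Phi(t)|\,dt\\
&\le C\int_{\tau_0}^\infty\Big(e^{-(1-\sigma_c)\tau}+e^{-(1-\sigma_c)\tau/2}|u|^{\frac{p+1}2}\Big)d\tau\le C(1+X^{1/2}).\qedhere
\end{align*}
\end{proof}

In the opposite direction, $D$ controls $X$ up to lower powers of $X$.

\begin{lem}\label{lem_X}
If $\psi_0$ is a Schwartz function, then $X\le C(1+D+X^{p/(p+1)})$.
\end{lem}

\begin{proof}
Fix $\eta\in C_0^\infty(\R)$ with $\eta=1$ near $\omega_*$. Split $g=g_1+g_2$ and $w=w_1+w_2$ by
\[
\widehat g_1=\eta\,\widehat g=\frac\eta m\,\widehat w,\qquad\widehat w_1=\eta\,\widehat w.
\]
Both $g_1$ and $w_1$ are convolutions of $w=u-u_0$ with fixed Schwartz functions. Therefore
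\[
\|g_1\|_{L^\infty}+\|w_1\|_{L^\infty}+\|w_1'\|_{L^\infty}\le CY,\qquad Y:=1+X^{1/(p+1)}.
\]
From Lemma~\ref{lem_m} (i) and (iv) we obtain $\|g_2\|_{H^{-1/4}}^2+\|w_2\|_{H^{1/4}}^2\le CD$. Let $\chi$ be any translate of a fixed nonnegative function in $C_0^\infty(\R)$ that equals $1$ on $[0,1]$. Then $\|\chi w\|_{H^{1/4}}\le C(Y+D^{1/2})$, and so
\begin{align*}
\int_\R\chi|u|^{p+1}d\tau&=\int_\R\chi\bar gu_0\,d\tau+\int_\R\bar g_1\,\chi w\,d\tau+\int_\R\bar g_2\,\chi w\,d\tau\\
&\le CX^{p/(p+1)}+C(Y+D^{1/2})^2.
\end{align*}
Now take the supremum over all translates and use $2<p$.
\end{proof}

Let $\varphi$ be the Schwartz function with $\widehat\varphi(\omega)=(\omega-\omega_*)e^{-\omega^2}$. The two lemmas combine to give the estimates used in the rest of the paper.

\begin{thm}\label{thm_apriori}
Let $\|\psi_0\|_{H^1}\le R$, $0<S<T$ and $S\le S_0$. Then the similarity variables with centre $S$ satisfy
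\begin{equation}\label{apriori}
\sup_{a\in\R}\int_a^{a+1}|u|^{p+1}d\tau\le C\qquad\text{and}\qquad\int_\R|\varphi*g|^2d\tau\le C.
\end{equation}
Moreover, for every interval $J\subset[0,S]$,
\begin{equation}\label{morrey}
\int_J|z(t)|^{p+1}dt\le C|J|^{\sigma_c}.
\end{equation}
\end{thm}

\begin{proof}
For Schwartz data, Lemmas~\ref{lem_D} and~\ref{lem_X} give $X\le C(1+X^{p/(p+1)})$. Since $X$ is finite, $X\le C$ and then $D\le C$. By \eqref{coerc} we have $\|\varphi*g\|_{L^2}^2\le CD$.

General data are approximated in $H^1$ by Schwartz functions. Then $z_j\to z$ uniformly on $[0,S]$, so $u_j\to u$ uniformly and $g_j\to g$ in $L^2(\R)$. Thus \eqref{apriori} passes to the limit.

For \eqref{morrey} we take the right endpoint of $J$ as the centre. The integral then equals $\int_{-\log|J|}^\infty e^{-\sigma_c\tau}|u|^{p+1}d\tau$, and $\sigma_c>0$.
\end{proof}

\section{Blow-up rate, stability of blow-up and global solutions}\label{sec_rate}

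The averaged bounds of Theorem~\ref{thm_apriori} still allow $|u|$ to have high and narrow peaks. In this section we exclude them. We begin with the solutions on which the second integral in \eqref{apriori} vanishes.

\begin{lem}\label{lem_rigid}
Assume that $\sup_a\int_a^{a+1}|u_\infty|^{p+1}d\tau<\infty$, and that $g_\infty=|u_\infty|^{p-1}u_\infty$ satisfies $u_\infty=K*g_\infty$ and $\varphi*g_\infty=0$. Then either $u_\infty=0$, or $u_\infty(\tau)=Ae^{i\gamma}e^{i\omega_*\tau}$ for some $\gamma\in\R$.
\end{lem}

\begin{proof}
The distribution $\widehat g_\infty$ is supported in $\{\omega_*\}$, so $g_\infty$ is a polynomial times $e^{i\omega_*\tau}$. The polynomial is constant because of the uniform bound. Hence $u_\infty=m(\omega_*)g_\infty=A^{1-p}|u_\infty|^{p-1}u_\infty$.
\end{proof}

The idea of the next proof is as follows. A high peak would have to be preceded by a long self-similar phase. The solution would then have to pass through the peak while emitting almost no radiation. This forces it to follow the holomorphic continuation in \eqref{star}, which does not solve the nonlinear equation.

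\begin{thm}\label{thm_rate}
Let $\|\psi_0\|_{H^1}\le R$. Then
\begin{equation}\label{rate}
|z(t)|\le C(S-t)^{-\mu}\qquad\text{for all }0\le t<S\le\min\{T,S_0\}.
\end{equation}
\end{thm}

\begin{proof}
Suppose not. Then there are solutions $\psi_j$ with $\|\psi_j(0)\|_{H^1}\le R$ and times $t_j<S_j<T_j$, $S_j\le S_0$, such that $\lambda_j:=|z_j(t_j)|^{-1/\mu}$ satisfies $\lambda_j/(S_j-t_j)\to0$. In particular $|z_j(t_j)|\to\infty$, so Lemma~\ref{lem_local} gives $t_j\ge t_*:=c_0(1+R)^{-1/\mu}$ for large $j$. With $\ell_j=\min\{S_j-t_j,t_*\}$ we have
\[
[t_j-\ell_j,t_j+\ell_j]\subset[0,S_j]\qquad\text{and}\qquad\lambda_j/\ell_j\to0.
\]

\emph{Step 1: An intermediate scale.} Let $u_j,g_j$ be the similarity variables of $\psi_j$ with centre $t_j$. The length of $[-\log\ell_j,-\log\lambda_j]$ tends to infinity. Divide this interval into equal parts whose number and length both tend to infinity. By \eqref{apriori} one of these parts, say $[\tau_j-L_j,\tau_j+L_j]$, satisfies
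\begin{equation}\label{small}
\int_{\tau_j-L_j}^{\tau_j+L_j}|\varphi*g_j|^2d\tau\to0.
\end{equation}
For $r_j=e^{-\tau_j}$ we have $\lambda_j/r_j\to0$ and $r_j/\ell_j\to0$. Define $Z_j(t)=r_j^\mu z_j(t_j+r_jt)$ if $t_j+r_jt\in[0,S_j]$, and $Z_j(t)=0$ otherwise. Put $F_j=|Z_j|^{p-1}Z_j$. The bound \eqref{morrey} is scale invariant. Together with H\"older's inequality it gives
\begin{equation}\label{morrey2}
\int_J|Z_j|^{p+1}dt\le C|J|^{\sigma_c},\qquad\int_J|F_j|\,dt\le C|J|^{\frac12-\mu}
\end{equation}
for all intervals $J\subset\R$.

\emph{Step 2: Passage to the limit.} Along a subsequence, $F_j\rightharpoonup F$ weakly in $L^{(p+1)/p}_\loc(\R)$. By \eqref{abel} and \eqref{kin} we have $|Z_j-IF_j|\le Rr_j^\mu\to0$ on every bounded interval, for large $j$. A dyadic decomposition and \eqref{morrey2} give
\[
\int_{-\infty}^{-L}|s|^{-1/2}|F_j(s)|\,ds\le CL^{-\mu},\qquad L>0,
\]
and the same holds for $F$. Convolution with an integrable kernel is compact on $L^{(p+1)/p}(-L,L)$. Hence $Z_j\to Z:=IF$ in $L^1_\loc(\R)$, and almost everywhere along a further subsequence. It follows that
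\begin{equation}\label{limit}
Z=IF\qquad\text{and}\qquad F=|Z|^{p-1}Z\qquad\text{a.e.\ on }\R.
\end{equation}

\emph{Step 3: The limit is self-similar for $t<0$.} We have
\[
u_j(\tau_j+\tau)=e^{-\mu\tau}Z_j(-e^{-\tau})\to e^{-\mu\tau}Z(-e^{-\tau})=:u_\infty(\tau)
\]
almost everywhere, and $g_j(\tau_j+\cdot)\rightharpoonup g_\infty=|u_\infty|^{p-1}u_\infty$ weakly in $L^1_\loc(\R)$. By the first bound in \eqref{apriori}, $(\varphi*g_j)(\tau_j+\cdot)\to\varphi*g_\infty$ pointwise. So \eqref{small} and Fatou's lemma give $\varphi*g_\infty=0$. Together with \eqref{apriori} and \eqref{limit}, this shows that Lemma~\ref{lem_rigid} applies.

To see that $u_\infty\ne0$, fix $t<0$ and apply Lemma~\ref{lem_local} with $t_1=t_j+r_jt$ and $M=\max\{1+R,|z_j(t_1)|\}$. Either $r_j|t|>c_0M^{-1/\mu}$, or $\lambda_j^{-\mu}\le2M$. In both cases $M>1+R$ for large $j$, and then
\[
|Z_j(t)|\ge\min\big\{c_0^\mu|t|^{-\mu},\tfrac12(r_j/\lambda_j)^\mu\big\}.
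\]
Thus $u_\infty\ne0$. For some $\gamma\in\R$ we conclude
\begin{equation}\label{past}
F=e^{i\gamma}f_*^+\qquad\text{a.e.\ on }(-\infty,0).
\end{equation}

\emph{Step 4: The limit has no negative frequencies.} By \eqref{morrey} and \eqref{kin} there are times $a_j\in[t_j-\ell_j,t_j-\ell_j/2]$ and $b_j\in[t_j+\ell_j/2,t_j+\ell_j]$ at which $\|\partial_x\psi_j\|_{L^2}^2\le C\ell_j^{\sigma_c-1}$. We subtract \eqref{duhF} at these two times and substitute $\omega=k^2$. This gives
\[
\int_0^\infty\omega^{1/2}\Big|\int_{a_j}^{b_j}e^{i\omega s}f_j(s)\,ds\Big|^2d\omega\le C\ell_j^{\sigma_c-1}.
\]
Let $H_j$ be the restriction of $F_j$ to $\{t:a_j\le t_j+r_jt\le b_j\}$, extended by zero. After rescaling, the last estimate reads
\[
\int_{-\infty}^0|\omega|^{1/2}|\widehat H_j(\omega)|^2d\omega\le C(r_j/\ell_j)^{1-\sigma_c}\to0.
\]
By \eqref{morrey2} we have $H_j\to F$ as tempered distributions. Hence $\widehat F$ is supported in $[0,\infty)$.

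\emph{Step 5: Continuation to $t>0$.} A tempered distribution whose Fourier transform is supported in $[0,\infty)$ is the boundary value of a function holomorphic in the upper half-plane. If it vanishes on an open interval, it vanishes identically; see \cite[Theorem 3.1.15 and Section 7.4]{Ho}. By Step 4, \eqref{past} and Proposition~\ref{prop_ss}~(i), this applies to $F-e^{i\gamma}f_*^+$. So $F=e^{i\gamma}f_*^+$ and $Z=IF=e^{i\gamma}z_*^+$ a.e.\ on $\R$. Proposition~\ref{prop_ss}~(i) now gives $|F|\ne|Z|^p$ a.e.\ on $(0,\infty)$, which contradicts \eqref{limit}.
\end{proof}

The constant in \eqref{rate} is uniform on bounded sets of data, and this has two consequences.

\begin{cor}[Stability of blow-up]\label{cor_stab}
The maximal time $T:H^1(\R)\to(0,\infty]$ is continuous. In particular, the data leading to finite time blow-up form an open subset of $H^1(\R)$.
\end{cor}

\begin{proof}
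Lower semicontinuity is part of the local theory. Let $\psi_{0,j}\to\psi_0$ in $H^1$, and suppose that $T<\infty$ and $T_j\ge T+h$ for all $j$ and some $h>0$. Theorem~\ref{thm_rate} with $S=S_0=T+h$ gives $|z_j(t)|\le Ch^{-\mu}$ for $t<T$. Then $z$ is bounded on $[0,T)$, which is impossible by \eqref{kin}.
\end{proof}

\begin{cor}\label{cor_global}
If $\|\psi_0\|_{H^1}\le R$ and $T=\infty$, then $\sup_{t\ge0}\|\psi(t)\|_{H^1}\le C$, with $C$ depending only on $p$ and $R$.
\end{cor}

\begin{proof}
Choose a smooth $\eta\ge0$ with $\eta(x)=x^2$ near $0$, $\eta''\le2$ and $\eta'$ compactly supported. The local virial identity of \cite{HL1} states that $V(t)=\int\eta|\psi(t)|^2dx$ satisfies
\[
V''=4\int_\R\eta''|\partial_x\psi|^2dx-\int_\R\eta''''|\psi|^2dx-4|z|^{p+1}.
\]
By the conservation laws, $|V|\le C$ and $V''\le C-4\frac{p-3}{p+1}|z|^{p+1}$. For an integer $l\ge1$ we use
\[
V(l+1)-2V(l)+V(l-1)=\int_{-1}^1(1-|s|)V''(l+s)\,ds
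\]
and find a time $t_l\in[l-\frac12,l+\frac12]$ with $|z(t_l)|\le C$. Then $\|\psi(t_l)\|_{H^1}\le C$. Put $t_0=0$. Theorem~\ref{thm_rate} with initial datum $\psi(t_l)$ and $S=S_0=3$ bounds $z$ on $[t_l,t_l+2]$, uniformly in $l\ge0$. These intervals cover $[0,\infty)$.
\end{proof}

\section{Self-similar asymptotics at the blow-up time}\label{sec_asymp}

In this last section $\psi$ is a fixed solution with $T<\infty$, and constants may depend on it. To prove that the phase converges we need the linearization at the self-similar solution. Its kernel is
\[
\kappa(\xi)=A^{p-1}e^{-i\omega_*\xi}K(\xi),\qquad\widehat\kappa(\omega)=\frac{m(\omega_*+\omega)}{m(\omega_*)}.
\]

\begin{lem}\label{lem_lin}
Let $y:\R\to\C$ be continuous with $|y(\tau)|\le C(1+|\tau|)$ and
\begin{equation}\label{lin}
y=\kappa*\big(y+(p-1)\Re y\big).
\end{equation}
Then $y$ is a purely imaginary constant.
\end{lem}

\begin{proof}
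By Lemma~\ref{lem_m} the smooth function $\nu=1/\widehat\kappa$ satisfies $\nu(0)=1$, $\Im\nu'(0)>0$ and $\omega\Im\nu(\omega)>0$ for $\omega\ne0$. The Fourier transforms of \eqref{lin} and of its complex conjugate give
\[
\begin{pmatrix}\nu(\omega)-\frac{p+1}2&-\frac{p-1}2\\[1mm]-\frac{p-1}2&\overline{\nu(-\omega)}-\frac{p+1}2\end{pmatrix}\begin{pmatrix}\widehat y\\[1mm]\widehat{\bar y}\end{pmatrix}=0
\]
in the sense of distributions. For $\omega\ne0$ this matrix is a real symmetric matrix plus $i$ times a definite diagonal matrix, so it is invertible. Hence $\widehat y$ is supported in $\{0\}$, and $y(\tau)=b_0+b_1\tau$. The first row now reads
\[
-i\nu'(0)b_1=(p-1)\Re(b_0+b_1\tau),\qquad\tau\in\R.
\]
Thus $\Re b_1=0$, that is, $-ib_1$ is real. Taking imaginary parts gives $b_1=0$, and then $\Re b_0=0$.
\end{proof}

We can now determine the behaviour of the solution at the origin.

\begin{prop}\label{prop_z}
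There are $\gamma\in\R$ and $\varepsilon\in(0,\mu)$ such that
\begin{equation}\label{zas}
z(t)=Ae^{i\gamma}(T-t)^{-\beta}\Big(1+\mathcal O\big((T-t)^\varepsilon\big)\Big),\qquad t\uparrow T.
\end{equation}
\end{prop}

\begin{proof}
We use the similarity variables with centre $T$. By Theorem~\ref{thm_rate} the function $u$ is bounded, and by Lemma~\ref{lem_local} we have $|u(\tau)|\ge c_0^\mu$ for large $\tau$. As $S\uparrow T$, the functions $g$ with centre $S$ are uniformly bounded by \eqref{rate} and converge almost everywhere to the one with centre $T$. So \eqref{apriori} and Fatou's lemma show that $\varphi*g\in L^2(\R)$ also for the centre $T$.

The function $K*g$ is bounded and uniformly continuous, and $|u_0|\le Re^{-\mu\tau}$. Hence every sequence $\tau_j\to\infty$ has a subsequence along which $u(\tau_j+\cdot)$ converges locally uniformly. The limit is nonzero and satisfies the assumptions of Lemma~\ref{lem_rigid}. For $v=e^{-i\omega_*\tau}u$ it follows that the bounded function
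\[
d(\tau)=\big||v(\tau)|-A\big|+\sup_{0\le h\le1}|v(\tau+h)-v(\tau)|,\qquad\tau\in\R,
\]
tends to zero as $\tau\to\infty$. It suffices to prove $d(\tau)=\mathcal O(e^{-\varepsilon\tau})$ for some $\varepsilon>0$, since then $v(\tau)=Ae^{i\gamma}+\mathcal O(e^{-\varepsilon\tau})$.

Suppose instead that $e^{\tau/j}d(\tau)$ is unbounded for every $j\in\mathbb N$. Choose $M_j$ so large that the bounded function $e^{\min\{\tau,M_j\}/j}d(\tau)$ has supremum at least $2j$. Choose $\tau_j$ where it attains at least half of its supremum. With $d_j=d(\tau_j)$ we get
\begin{equation}\label{select}
d_je^{\tau_j/j}\ge j\qquad\text{and}\qquad d(\tau_j+\tau)\le2d_je^{|\tau|/j},\quad\tau\in\R.
\end{equation}
In particular $\tau_j\to\infty$ and $d_j\to0$. For large $j$ let $e^{i\gamma_j}=v(\tau_j)/|v(\tau_j)|$ and
\[
y_j(\tau)=\frac{e^{-i\gamma_j}v(\tau_j+\tau)-A}{d_j}.
\]
Then $|y_j(0)|\le1$. Summing increments and using \eqref{select} gives $|y_j(\tau)|\le C(1+|\tau|)e^{|\tau|/j}$. Let $N(v)=|v|^{p-1}v$. From \eqref{conv} and $\widehat\kappa(0)=1$ we obtain
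\[
y_j=e_j+\kappa*h_j,\qquad h_j=\frac{N(A+d_jy_j)-N(A)}{A^{p-1}d_j},\qquad|e_j(\tau)|\le\frac{Re^{-\mu(\tau_j+\tau)}}{d_j}.
\]
By \eqref{select}, $e_j\to0$ locally uniformly. Since $v$ is bounded, $|h_j|\le C|y_j|\le Ce^{\mu|\tau|/2}$ for large $j$. Moreover $e^{\mu|\xi|/2}\kappa(\xi)$ is integrable, so the functions $\kappa*h_j$ are locally equicontinuous.

Along a subsequence we therefore have $y_j\to y$ and $h_j\to y+(p-1)\Re y$ locally uniformly. The limit satisfies $|y(\tau)|\le C(1+|\tau|)$ and \eqref{lin}. On the other hand, letting $j\to\infty$ in $d(\tau_j)/d_j=1$ gives
\[
|\Re y(0)|+\sup_{0\le h\le1}|y(h)-y(0)|=1.
\]
This contradicts Lemma~\ref{lem_lin}.
\end{proof}

The Green's function carries \eqref{zas} from the origin to the whole line, and we arrive at our main theorem.

\begin{thm}[Universality of blow-up]\label{thm_main}
Let $p>3$ and $\psi_0\in H^1(\R)$, and assume that the solution $\psi$ of \eqref{NLS} has finite maximal time $T$. Then there are $\gamma\in\R$ and $\varepsilon>0$ such that the following holds as $t\uparrow T$.
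\begin{enumerate}
\item[(i)] The rescaled solution converges uniformly to the profile \eqref{Q}:
\[
\sup_{y\in\R}\Big|(T-t)^\beta\,\psi\big(t,y\sqrt{T-t}\big)-e^{i\gamma}Q(y)\Big|=\mathcal O\big((T-t)^\varepsilon\big).
\]
\item[(ii)] The kinetic energy satisfies
\[
\|\partial_x\psi(t)\|_{L^2}^2=\frac{2A^{p+1}}{p+1}\,(T-t)^{\sigma_c-1}\Big(1+\mathcal O\big((T-t)^\varepsilon\big)\Big).
\]
\item[(iii)] $\psi(t)$ converges in $L^2_\loc(\R)$ to a function $\psi_T$ with
\[
\psi_T-e^{i\gamma}B|x|^{-\frac1{p-1}-2i\omega_*}\in H^{\sigma_c+\varepsilon}_\loc(\R),
\]
where $B\ne0$ is the constant from Proposition~\ref{prop_ss}.
\end{enumerate}
\end{thm}

\begin{proof}
Take $\gamma$ and $\varepsilon$ from Proposition~\ref{prop_z}. Assertion (ii) follows from \eqref{zas} and \eqref{energy}. By \eqref{zas} the function $\varrho(s)=f(s)-e^{i\gamma}f_*(s-T)$ satisfies $|\varrho(s)|\le C(T-s)^{-\mu-\frac12+\varepsilon}$ on $[0,T)$. From \eqref{duh} and \eqref{Psi} we get
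\begin{equation}\label{split}
\begin{split}
\psi(t,x)-e^{i\gamma}\Psi(t-T,x)={}&(e^{it\partial_x^2}\psi_0)(x)+i\int_0^tG(t-s,x)\varrho(s)\,ds\\
&-ie^{i\gamma}\int_{-\infty}^0G(t-s,x)f_*(s-T)\,ds.
\end{split}
\end{equation}

(i) The first and third terms on the right are uniformly bounded. Since $\varepsilon<\mu$, the second is bounded by
\[
C\int_{-\infty}^t(t-s)^{-1/2}(T-s)^{-\mu-\frac12+\varepsilon}ds=C'(T-t)^{-\mu+\varepsilon}.
\]
Now use Proposition~\ref{prop_ss}~(ii).

(iii) As $t\uparrow T$, the first term in \eqref{split} converges in $H^1(\R)$ and the third in $C^1_\loc(\R)$. For the second term put $\sigma=\sigma_c+\varepsilon<\frac12$ and define $q\in(1,2)$ by $\frac1q=\frac34-\frac\sigma2=\frac12+\mu-\frac\varepsilon2$. Then $\varrho\in L^q(0,T)$. The substitution $\omega=k^2$ and the embedding $L^q(\R)\subset\dot H^{\frac\sigma2-\frac14}(\R)$ give
\[
\int_\R\langle k\rangle^{2\sigma}\Big|\int_Je^{ik^2s}\varrho(s)\,ds\Big|^2dk\le C\|\varrho\|_{L^q(J)}^2
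\]
for all intervals $J\subset[0,T)$; for $|k|\le1$ one simply uses $\|\varrho\|_{L^1(J)}\le C\|\varrho\|_{L^q(J)}$. Hence the second term converges in $H^\sigma(\R)$. Proposition~\ref{prop_ss}~(iii) completes the proof.
\end{proof}

\begin{rem}\rm
The restriction $p>3$ cannot be dropped. For $p=3$ we have $\alpha=0$, and \eqref{rot2} shows that $\Im m$ has no zero. In that case there are pseudoconformal blow-up solutions which violate \eqref{rate}; see \cite{AT,HL1}. We do not classify blow-up at the critical power.
\end{rem}

We end with the three-dimensional model, for which blow-up solutions were found in \cite{ADFT}.

\begin{exa}\rm
Let $\Phi$ be a finite energy solution of the free Schr\"odinger equation in $\R^3\setminus\{0\}$ with the nonlinear point interaction
\[
\Phi(t,x)=\frac{q(t)}{4\pi|x|}-\frac1{8\pi}|q(t)|^{p-1}q(t)+o(1),\qquad x\to0.
\]
The non-radial part of $\Phi$ evolves freely. If $\Phi_{\rm rad}(t,r)$ denotes the spherical mean, then $\psi(t,x)=4\pi|x|\Phi_{\rm rad}(t,|x|)$ is an even $H^1$-solution of \eqref{NLS} with $\psi(t,0)=q(t)$. Therefore, for $p>3$, the charge of every solution that blows up at a finite time $T$ satisfies
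\[
q(t)=Ae^{i\gamma}(T-t)^{-\frac1{2(p-1)}-i\omega_*}\Big(1+\mathcal O\big((T-t)^\varepsilon\big)\Big),\qquad t\uparrow T.
\]
\end{exa}

\end{document}
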